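\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hull}{Hull}
\def\vp{\varepsilon}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Ch{\widehat{\mathbb{C}}}
\def\m{\mathfrak{m}}
\def\h{\mathfrak{h}}
\def\M{\mathfrak{M}}
\def\cS{\mathcal{S}}
\def\cR{\mathcal{R}}

\title{Circle packings of stable maps and round Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\alpha$-stable random planar maps have a conformal scaling limit for every $\alpha\in[3/2,2)$, including the case of $3/2$-stable maps. We draw the map on the sphere using a circle packing in which every face carries a disk. This drawing converges, jointly with the graph distance, to a homeomorphism from the stable carpet onto a round Sierpi\'nski carpet of zero area, and the disks of the large faces converge to the holes. The limit does not depend on the weight sequence. Up to conformal and anticonformal automorphisms of the sphere it is determined by the stable carpet, which therefore has a canonical conformal structure.
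\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Stable maps are random planar maps whose face degrees have a heavy tail. Their large faces are thought of as discrete versions of the loops of a conformal loop ensemble (CLE) on a Liouville quantum gravity (LQG) surface. For instance, Kammerer \cite{Kam} showed that the degrees of the large faces of $3/2$-stable maps, and their dual distances to the boundary, have a scaling limit which can be read on a $\mathrm{CLE}_4$ decorating a critical LQG disk. Curien, Miermont and Riera \cite{CMR} then proved that stable maps with their graph distance converge to a random metric space, the stable carpet or gasket.

These results concern lengths and distances. They do not say whether stable maps have a \emph{conformal} geometry in the limit, although this is what the comparison with CLE is about. Does a conformal drawing of a large stable map converge? Are its large faces even visible in such a drawing?

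Conformal drawings are now known to converge for several models without large faces. These include the Tutte embedding of mated-CRT maps \cite{GMS}, the Cardy embedding \cite{HSun} and the circle packing \cite{HWWM} of uniform triangulations, the circle packing of tree-weighted maps \cite{HY}, and the uniformization of Fortuin--Kasteleyn maps \cite{OAI}. In each case the limit is an LQG surface, whose conformal structure is available from the outset. For stable maps we are not aware of any previous result, even of tightness.

In this article we prove the convergence of the circle packing of stable maps in the whole range $\alpha\in[3/2,2)$ where the metric limit is a carpet. The limiting conformal structure is built from the maps themselves, without CLE or LQG. We do not prove that it agrees with that of the CLE carpet; see Section \ref{s:disc}.

\subsection{Background}

\paragraph{Stable maps.}
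Let $\mathbf q=(q_k)_{k\ge1}$ be a sequence of non-negative numbers. The weight of a rooted bipartite planar map is the product of $q_{\deg(f)/2}$ over its faces $f$. Let $W^{(p)}$ be the total weight of the maps whose root face has degree $2p$, the weight of the root face being omitted, and let $\P^{(p)}$ be the associated probability measure. The contour of the root face is called the boundary, and the other faces are inner faces. We assume throughout that
\[
W^{(p)}\sim C\,c_{\mathbf q}^{\,p}\,p^{-a}\quad\text{as }p\to\infty,\qquad\text{with } a\in[2,5/2),
\]
and we set $\alpha=a-1/2$. This is the assumption of non-genericity with exponent $\alpha$ made in \cite{CMR}; see Chapter 5 of \cite{StFlour}.

Theorems 1.1 and 1.2 of \cite{CMR} state the following, where $r_n=(s_{\mathbf q}n)^{1/(2\alpha)}$ for some constant $s_{\mathbf q}>0$. Sample a map with $n$ vertices proportionally to its weight, divide its graph distance by $r_n$ and equip it with the uniform measure on vertices. This space converges in distribution, for the Gromov--Hausdorff--Prokhorov topology, to the \emph{$\alpha$-stable carpet}. The law of the limit depends only on $\alpha$, and it is a.s.\ homeomorphic to the Sierpi\'nski carpet. In particular it has no local cut points.

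We work with the map $\M_n$ conditioned to have \emph{at least} $n$ vertices. Its number of vertices divided by $n$ converges to a variable $U$ with $\P(U>x)=x^{-1-1/\alpha}$ for $x\ge1$. So $\M_n$, rescaled by $r_n$, converges to the stable carpet with distances multiplied by an independent factor $U^{1/(2\alpha)}$. We denote this geodesic space by $(\cS,d,\mathrm{Vol})$. It is the image of $[0,1]$ under a map which sends the Lebesgue measure to $\mathrm{Vol}$ and is H\"older continuous of any exponent less than $1/(2\alpha)$ \cite{LGM,CMR}. Hence, for some random $c>0$,
\begin{equation}\label{e:vol}
\mathrm{Vol}(B(x,\vp))\ge c\,\vp^4\qquad\text{for all }x\in\cS,\ \vp\le1 .
\end{equation}

\paragraph{The circle packing of a map.}
Let $T(\m)$ be the second barycentric subdivision of a map $\m$. It is a simple triangulation of the sphere. It has one vertex in the middle of each face $f$, the \emph{centre} of $f$. Its other vertices, among which are those of $\m$, are called \emph{ordinary}.

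In the first subdivision, the four triangles around the midpoint of an edge $e$ form a quadrilateral, whose corners are the endpoints of $e$ and the centres of the faces on its two sides. The part of $T(\m)$ in this quadrilateral is the \emph{tile} of $e$. The \emph{trace} of an ordinary vertex $w$ is $\{w\}$ if $w$ is a vertex of $\m$. Otherwise it is the set of endpoints of the one or two edges whose tiles contain $w$.

By the Koebe--Andreev--Thurston theorem, $T(\m)$ is the oriented tangency graph of a family $(D_w)$ of closed round disks of $\Ch$ with disjoint interiors, which is unique up to M\"obius transformations. We write $D_f$ for the disk of the centre of $f$. To normalize the packing of $\M_n$, we pick three distinct uniform vertices $y_1^n,y_2^n,y_3^n$ and a uniform tangency point on the circle of each of them, and we send these points to $0,1,\infty$. The drawing is encoded by the compact set
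\[
G_n=\{(v,z):\ z\in D_w\text{ for some ordinary }w\text{ whose trace contains }v\}\subset V(\M_n)\times\Ch .
\]
A \emph{round carpet} is a subset of $\Ch$ which is homeomorphic to the Sierpi\'nski carpet and whose complementary components are round disks.

\subsection{Main results}

\begin{theorem}\label{t:main}
Let $\alpha\in[3/2,2)$ and let $y_1,y_2,y_3$ be independent points of $\cS$ of law $\mathrm{Vol}$. There is a random homeomorphism $\varphi$ from $\cS$ onto a round carpet $\cR$ of zero area such that
\[
\Big(V(\M_n),\ \frac{d_{\mathrm{gr}}}{r_n},\ \mathrm{vol}_n,\ (y_i^n)_{i\le3},\ G_n\Big)
\mathop{\longrightarrow}_{n\to\infty}^{(\mathrm d)}
\big(\cS,\ d,\ \mathrm{Vol},\ (y_i)_{i\le3},\ \mathrm{graph}(\varphi)\big),
\]
where $\mathrm{vol}_n$ is the uniform measure. The law of the limit depends on $\mathbf q$ only through $\alpha$. Moreover, $(\cS,d,\mathrm{Vol},(y_i)_{i\le 3})$ determines $\varphi$ up to complex conjugation.
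\end{theorem}

The topology is the usual extension of the Gromov--Hausdorff--Prokhorov topology \cite{Khe}. After isometric embeddings in a common compact space $Z$, the spaces, measures and marked points converge, and $G_n$ converges for the Hausdorff distance in $Z\times\Ch$. Thus the convergence of the drawing is uniform, and the disks of the ordinary vertices become uniformly small.

The second result describes the large faces. It is a conformal counterpart of Theorem \mbox{1.4} of \cite{Kam}, with the position of a face in place of its distance to the boundary.

\begin{theorem}\label{t:faces}
Let $(f_i^n)_{i\ge1}$ be the faces of $\M_n$ ranked by non-increasing degree. Jointly with Theorem \ref{t:main}, for the product topology,
\[
\big(\deg(f_i^n)/r_n^2,\ D_{f_i^n}\big)_{i\ge1}\mathop{\longrightarrow}_{n\to\infty}^{(\mathrm d)}(\ell_i,D_i)_{i\ge1},
\]
where $\ell_i>0$ and the $D_i$ are the closures of the components of $\Ch\setminus\cR$, each listed once.
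\end{theorem}

\subsection{Outline}

Section \ref{s:prel} recalls the peeling exploration and the discrete modulus of a family of paths.

Section \ref{s:arcs} contains the key estimate: the modulus of the paths joining two boundary arcs is tight. A short exploration hides most of one arc behind finitely many faces, each of which can be blocked at unit cost. The modulus is almost additive along the boundary, and the law of the unexplored map is invariant under rotation. So the part of the arc which is left exposed carries only a small fraction of the modulus. We then iterate.

In Section \ref{s:local} we deduce that small balls of the map are ``regular'' with high probability. In Section \ref{s:scales} we show that \emph{every} point is surrounded by regular balls at most scales. In Section \ref{s:limits} we turn regularity into distortion bounds for the packing, and prove that subsequential limits are homeomorphisms onto round carpets. In Section \ref{s:unique} we show that two limits over the same stable carpet coincide. Section \ref{s:disc} discusses what remains open.

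Several tools come from earlier work. The discrete modulus is that of Cannon \cite{Can} and Schramm \cite{Sch}, related to circle packings by He and Schramm \cite{HS95}. Lemma \ref{l:add} is a discrete analogue of the almost additivity of large conformal widths used in complex dynamics \cite{Kahn}. The exploration of Section \ref{s:arcs} is adapted from face percolation \cite{AC,CR}. Section \ref{s:scales} plays the role of the independence across annuli of the Gaussian free field \cite{MQ}. The two exceptional disks in Lemma \ref{l:circle} follow an idea of Bonk \cite{Bon}. The covering argument of Section \ref{s:unique} is in the spirit of \cite{HK}, and its last step is the fixed point method of \cite{HS93}.

\section{Preliminaries on stable maps and the discrete modulus}\label{s:prel}

We set $\beta=a-1\in[1,3/2)$. Balls $B(v,R)$ are closed. All the graph distances that matter tend to infinity, so we round radii to integers and ignore bounded additive errors. In particular we locate an ordinary vertex in $\m$ through its trace. The trace of a path of $T(\m)$ is the union of the traces of its ordinary vertices. The diameter of a face is that of its contour, for the graph distance of the map.

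\subsection{The peeling exploration}

We refer to \cite{Budd,StFlour} for the following facts, and to \cite{BCM} for the case $a=2$. Set
\[
g(p)=c_{\mathbf q}^{-p}W^{(p)},\qquad \nu(k)=q_{k+1}c_{\mathbf q}^k,\qquad \nu(-k-1)=2W^{(k)}c_{\mathbf q}^{-k-1}\qquad(k\ge0).
\]
Then $\nu$ is a probability measure, with $\nu(-k)\sim C_1k^{-1-\beta}$ and $\nu([k,\infty))\sim C_2k^{-\beta}$ for some $C_1,C_2>0$. The random walk $(S_n)$ with step law $\nu$, divided by $n^{1/\beta}$, converges to a strictly stable process with jumps of both signs. Cutting a time interval of length $cx^\beta$ into pieces of length $n$, one deduces the standard bound
\begin{equation}\label{e:max}
\P\big(\max_{i\le n}|S_i|\ge x\big)\le Cnx^{-\beta}.
\end{equation}
Let $h^\downarrow(k)=4^{-k}\binom{2k}{k}$, which is decreasing, and $h^\uparrow(k)=2kh^\downarrow(k)\asymp\sqrt k$, which is increasing. The function $h^\uparrow$ is harmonic for the walk killed on entering $\mathbb Z_{\le0}$.

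A peeling exploration starts from the root face. At each time, the unexplored part of the map lies in vertex-disjoint \emph{holes}. Peeling an edge of a hole either reveals a new face, or glues this edge to another edge of the hole, which splits the hole in two. Under $\P^{(p)}$, at any stopping time, the maps which fill the holes are independent, of laws $\P^{(p_i)}$, where the $p_i$ are the half-perimeters of the holes.

In a hole of half-perimeter $p$, a face of degree $2k+2$ is revealed with probability $\nu(k)g(p+k)/g(p)$. A hole of half-perimeter $k$ is cut off on a given side of the peeled edge with probability $\frac12\nu(-k-1)g(p-k-1)/g(p)$. To \emph{fill in} a hole is to reveal it entirely. A \emph{junction} of a hole is a vertex of its boundary which is incident to an edge of the explored map not lying on this boundary. The map in the hole is attached to the other edges only at the junctions.

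Let $\P^{(p)}_\bullet$ be the Boltzmann law on maps with a distinguished vertex $y$. If one fills in the holes which do not contain $y$, the half-perimeter jumps from $p$ to $p+k$ with probability $\nu(k)h^\downarrow(p+k)/h^\downarrow(p)$, until it hits $0$. It is therefore a martingale. The remaining hole contains a pointed Boltzmann map.

Finally, $\E^{(p)}[\#V]=h^\downarrow(p)/g(p)\asymp p^\alpha$, and $\#V/\E^{(p)}[\#V]$ converges in law to a positive variable of mean one (Proposition 10.4 of \cite{StFlour}). So this ratio is uniformly integrable. It follows that an event has small probability under $\P^{(p)}$ if and only if it has small probability under $\P^{(p)}_\bullet$, uniformly in $p$. We switch freely between these two laws.

\subsection{Distances to the distinguished vertex}

We use two descriptions of $\P^{(p)}_\bullet$ which come from the bijection of \cite{BDG}.
\begin{enumerate}[(B1)]
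\item The distances to $y$ along the boundary form, up to an additive constant, a uniform bridge with $2p$ steps $\pm1$. The leftmost geodesics from the boundary corners to $y$ cut the map into $p$ \emph{slices}, one for each down-step. The slices are i.i.d.\ and independent of the bridge, and their law does not depend on $p$ \cite{BG}.
\item The edges correspond to the individuals of $p$ independent critical Galton--Watson trees whose offspring law $\mu$ satisfies $\mu([k,\infty))\sim Ck^{-\alpha}$. The inner faces of degree $2k$ correspond to the individuals with $k$ children, and the vertices other than $y$ to the leaves \cite{JS}. Given this forest, the distances to $y$ along the contours of the faces are independent uniform bridges, up to additive constants and cyclic shifts.
\end{enumerate}
By (B2), in probability, the number of edges is of order $p^\alpha$, the largest inner degree is of order $p$, and the number of faces of degree at least $\vp p$ is bounded. The same holds for $\M_n$ with $r_n^2$ in place of $p$. More precisely, its ranked degrees divided by $r_n^2$ converge to a multiple of the jumps of a stable excursion, which are positive and distinct \cite{LGM}.

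Let $\overline\P{}^{(p)}$ be the mixture of the laws $\P^{(k)}$, $2p\le k\le4p$, with weights proportional to $\nu(k-1)$.

\begin{lemma}\label{l:reroot}
Fix $C>1$ and assume that $n/C\le p^\alpha\le Cn$. Let $\mathcal E$ be a set of unrooted maps with at least $n$ vertices, at most $Cn$ edges, and between $1$ and $C$ faces of half-degree in $[2p,4p]$. Then $\P(\M_n\in\mathcal E)\asymp\overline\P{}^{(p)}(\mathcal E)$, with constants depending only on $C$ and $\mathbf q$.
\end{lemma}

\begin{proof}
For a map of $\mathcal E$, a proportion of order $p/n$ of the rootings give a root face of half-degree in $[2p,4p]$. The weight of all these rooted maps is $\sum_kq_kW^{(k)}\P^{(k)}(\mathcal E)$. Since $q_kW^{(k)}=c_{\mathbf q}\nu(k-1)g(k)$, this is of order $p^{-2\alpha}\overline\P{}^{(p)}(\mathcal E)$. The weight of all the maps with at least $n$ vertices is of order $n^{-1-1/\alpha}$, and $(p/n)n^{-1-1/\alpha}\asymp p^{-2\alpha}$.
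\end{proof}

The conditions of the lemma hold with high probability under $\overline\P{}^{(p)}$ for suitable $C$ and $n$. They also hold with high probability for $\M_n$, for one of a bounded number of values of $p$. So properties which hold with high probability pass from $\M_n$ to $\overline\P{}^{(p)}$ and back.

For instance, the diameter divided by $\sqrt p$ is tight under $\overline\P{}^{(p)}$. Hence the largest oscillation of $d(\cdot,y)$ in $p$ independent slices is $O(\sqrt p)$ in probability. So the oscillation in one slice exceeds $R$ with probability $O(R^{-2})$. By (B1),
\begin{equation}\label{e:diam}
\diam(\m)/\sqrt p\ \text{ is tight under }\P^{(p)},\qquad\text{and}\qquad \P_\bullet^{(1)}\big(d(\text{root},y)\ge R\big)\le CR^{-2}.
\end{equation}

\subsection{The discrete modulus}

A weight is a non-negative function $\omega$ on the vertices of a graph, and its energy is $\sum_w\omega(w)^2$. The weight of a path is the sum of $\omega$ over its set of vertices. The modulus $\Mod(\Gamma)$ of a family of paths is the least energy of a weight for which all the paths of $\Gamma$ have weight at least $1$.

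The modulus is subadditive, and it is additive for families which use disjoint sets of vertices. It does not decrease when the paths are replaced by subpaths. The paths through a given vertex have modulus at most $1$. By convex duality \cite{APC},
\begin{equation}\label{e:dual}
\frac1{\Mod(\Gamma)}=\min_P\sum_wP(w\in\gamma)^2,
\end{equation}
where $P$ ranges over the laws of a random path $\gamma\in\Gamma$.

Let $\m$ be a map with a boundary, and let $T^\circ(\m)$ be $T(\m)$ without the centre of the root face. By boundary edges we mean the $2p$ sides of the root face. For a boundary edge $e$, let $b(e)$ be the vertex of $T(\m)$ between the midpoint of $e$ and this centre. The vertices $b(e)$ lie in cyclic order on the outer face of $T^\circ(\m)$. For two sets $I,J$ of boundary edges, we define
\[
X_\m(I,J)=\Mod\big(\text{paths from }b(I)\text{ to }b(J)\text{ in }T^\circ(\m)\big)\le\#I .
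\]

\begin{lemma}\label{l:tile}
Let $\h$ fill a hole of an exploration of $\m$, and let $I,J$ be sets of boundary edges of $\h$. Consider the paths of $T(\m)$ which go from a tile of $I$ to a tile of $J$, stay in the tiles of $\h$, and avoid the centres of the explored faces. Their modulus is at most $CX_\h(I,J)$, for a universal constant $C$.
\end{lemma}

\begin{proof}
There is a natural graph homomorphism from the union of these tiles to $T(\h)$. It sends the centres of the explored faces to the centre of the root face, and elsewhere it is at most two-to-one. So we may work in $T^\circ(\h)$. Every vertex of the tile of $e$ is joined to $b(e)$ through the interior of this tile. Take a weight which is admissible for $X_\h(I,J)$. To each vertex lying in a tile of $I$, add the total weight of the interior of one such tile, and do the same for $J$. The new weight is admissible for our family. Since tiles have bounded size and disjoint interiors, the energy is multiplied by at most a constant.
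\end{proof}

\section{The modulus between two boundary arcs is tight}\label{s:arcs}

\begin{proposition}\label{p:arcs}
For every $c>0$,
\[
\lim_{K\to\infty}\ \limsup_{p\to\infty}\ \sup_{I,J}\ \P^{(p)}\big(X(I,J)>K\big)=0,
\]
where the supremum is over the pairs of boundary arcs separated by at least $cp$ edges on both sides.
\end{proposition}

\subsection{Almost additivity}

\begin{lemma}\label{l:add}
Let $I,J$ be disjoint boundary arcs of a map. There is a set $Z\subset I$ with $\#Z\le X(I,J)$ such that $X(A,J)\le25(1+\#(Z\cap A))$ for every arc $A\subset I$.
\end{lemma}

\begin{proof}
Cut $I$, from left to right, into minimal arcs $I_1,\dots,I_m$ with $X(I_i,J)\ge24$, and a remainder of smaller modulus. Each piece has modulus at most $25$. Let $Z$ consist of the last edges of the $I_i$. The bound on $X(A,J)$ follows by subadditivity, and it remains to prove that $X(I,J)\ge m$.

Let $P_i$ be an optimal law in \eqref{e:dual} on simple paths from $b(I_i)$ to $b(J)$. By Cauchy--Schwarz, independent paths of laws $P_i$ and $P_j$ meet with probability at most $1/24$. Call a path $\gamma$ from $b(I_i)$ \emph{light} if $P_j(\text{meeting }\gamma)\le1/4$ for $j\in\{i-1,i+1,i+2\}$. By Markov's inequality, light paths have $P_i$-probability at least $1/2$. We can therefore choose successively light paths $\gamma_2,\gamma_4,\dots$ from $b(I_2),b(I_4),\dots$, each disjoint from the previous one.

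For odd $i$, let $\Gamma_i$ be the family of paths from $b(I_i)$ to $b(J)$ which avoid $\gamma_{i-1}$ and $\gamma_{i+1}$, when these exist. Then $P_i(\Gamma_i)\ge1/2$, so that $\Mod(\Gamma_i)\ge6$ by \eqref{e:dual}.

Suppose that three paths from $b(I)$ to $b(J)$ start in left-to-right order, and that the middle one is disjoint from the other two. Then it separates them, by the Jordan curve theorem, so they are disjoint. Applying this repeatedly, we see that the families $\Gamma_i$ use disjoint sets of vertices. Hence $X(I,J)\ge3m$.
\end{proof}

\subsection{Hiding an arc behind large faces}

We now describe an exploration which removes an arc $I$ from the boundary of the hole. One edge of the hole is marked, and at each step we peel it.
\begin{itemize}
\item If a face of degree $2k+2$ is revealed, we mark the first or the last of its $2k+1$ new edges, according to a fair coin.
\item If the marked edge is glued to an edge on its left (resp.\ right), we fill in the hole which is cut off, and mark the first remaining edge on the left (resp.\ right).
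\end{itemize}
Let $2L_i$ and $2R_i$ be the total changes, caused by the first $i$ steps, in the numbers of edges to the left and to the right of the mark. The half-perimeter has changed by $L_i+R_i$.

The steps are grouped in \emph{blocks} of $\lceil u^\beta\rceil$ steps. At the start of each block we move the mark to the leftmost remaining edge of $I$. If there is no such edge, we stop. These moves go to the right and are not counted in $L$ and $R$. A revealed face of degree $2k+2$ is called \emph{small} if $k\le v$ and \emph{large} otherwise. The edges of a revealed face which remain on the hole always form an arc with no junction inside.

We first study the \emph{free} exploration. It is run on an infinite line of edges, with the factors $g(\cdot)/g(\cdot)$ removed from the transition probabilities. Its steps are i.i.d., and each of $L$ and $R$ is a random walk with step law $(\nu+\delta_0)/2$. Set $\chi=3/2-\beta\in(0,1/2]$.

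\begin{lemma}\label{l:hide}
Let $j$ be large enough, and assume that $e^{4j^7}\le4p_0$ and $\#I\le4p_0$. Take
\[
u=p_0e^{-j^7},\qquad v=p_0e^{-2j^7},\qquad x=p_0/j^2 .
\]
With probability at least $1-Cj^{-2}$, the free exploration has the following properties:
\begin{enumerate}[(i)]
\item $|L|+|R|$ stays at most $x$;
\item the number $N$ of large faces revealed is at most $j^2e^{3j^7}$;
\item at the end, at most $j^2e^{-\chi j^7}p_0$ edges of the hole belong to small faces.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the largest decrease of $R$ during a block, measured from the start of the block. The block removes at least $\Pi$ of the original edges, starting from the marked one and going right. For $z\ge Cu$, decompose according to the first step at which $|R|$ reaches $z$. By \eqref{e:max} and the left tail of $\nu$, we get $\P(\Pi\ge z)\ge c(u/z)^\beta$. Thus $\E[\Pi\wedge p_0]\ge cu\Lambda$, where $\Lambda=1$ if $\beta>1$ and $\Lambda=j^7$ if $\beta=1$. By Wald's identity, the number $B$ of blocks and the number $\tau$ of steps satisfy
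\[
\E B\le\frac{Cp_0}{u\Lambda},\qquad \E\tau\le Cp_0^\beta\,\frac{e^{-(\beta-1)j^7}}{\Lambda}\le Cp_0^\beta j^{-7}.
\]
So $\P(\tau>p_0^\beta j^{-5})\le Cj^{-2}$. By \eqref{e:max}, the probability that (i) fails before time $p_0^\beta j^{-5}$ is at most $Cj^{2\beta-5}\le Cj^{-2}$. Next, $\E N\le Cv^{-\beta}\E\tau\le Ce^{3j^7}$, which gives (ii).

For (iii), let $\mathcal A$ be the event that $\min_{i\le m}L_i\ge-k$. By the harmonicity of $h^\uparrow$ and the Harris inequality,
\[
h^\uparrow(k+1)=\E\big[h^\uparrow(k+1+L_m);\mathcal A\big]\ge c\,m^{1/(2\beta)}\,\P(L_m\ge m^{1/\beta})\,\P(\mathcal A).
\]
Hence $\P(\mathcal A)\le C(k+1)^{1/2}(m+1)^{-1/(2\beta)}$. A face of degree $2k+2$ placed on the left of the mark has left the boundary of the hole as soon as $L$ has decreased by more than $k$. The same holds on the right. So the expected number of edges that the small faces of a block leave on the hole at the end of this block is at most
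\[
C\sum_{0\le k\le v}\nu(k)(k+1)^{3/2}\sum_{0\le m\le u^\beta}(m+1)^{-1/(2\beta)}\le Cv^{3/2-\beta}u^{\beta-1/2}=Cu\,e^{-\chi j^7}.
\]
Wald's identity and Markov's inequality give (iii).
\end{proof}

\subsection{Proof of Proposition \ref{p:arcs}}

Fix $j_0$ large, and then $p_0$ large. For $j\ge j_0$, set $K_j=e^{4j^7}$ and $\sigma_j=\sum_{j_0\le i<j}i^{-2}$. We may assume that $20\sigma_\infty\le c\wedge1$. Let $\mathcal C_j$ be the set of triples $(p,I,J)$ such that $|p-p_0|\le\sigma_jp_0$ and the arcs $I,J$ are separated by at least $(c-6\sigma_j)p_0$ edges on both sides. Define
\[
m_j=\inf_{(p,I,J)\in\mathcal C_j}g(p)\,\P^{(p)}\big(X(I,J)\le K_j\big).
\]
We will prove that
\begin{equation}\label{e:rec}
m_j\ge(1-Cj^{-2})\,m_{j+1}\qquad\text{as long as }K_j\le4p_0 .
\end{equation}
When $K_j>4p_0$, the bound $X(I,J)\le K_j$ always holds. Since $g(p)\sim Cp^{-a}$, it then follows from \eqref{e:rec} that
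\[
\liminf_{p_0\to\infty}\ \inf_{I,J}\ \P^{(p_0)}\big(X(I,J)\le K_{j_0}\big)\ge(1+\sigma_\infty)^{-a}\prod_{j\ge j_0}(1-Cj^{-2}).
\]
The right-hand side tends to $1$ as $j_0\to\infty$, which proves the proposition.

To prove \eqref{e:rec}, let $(p,I,J)\in\mathcal C_j$. Run the above exploration on a map $\m$ of law $\P^{(p)}$, keeping the hole which contains $J$. Consider an outcome satisfying (i)--(iii) of Lemma \ref{l:hide}. By (i), it removes at most $4x$ original edges on each side of $I$, so it does not reach $J$. Its probability is its free probability times $g(p')/g(p)$, where $p'$ is the final half-perimeter. Given this outcome, the map $\h$ in the hole has law $\P^{(p')}$.

Let $I'$ be the arc of new edges of the hole, extended by one edge on each side. Obtain $E\subset I'$ by deleting the edges of each large face, except the first and the last one. Then $E$ is a union of at most $N+1$ arcs, which we denote by $A$. It contains the two edges of the hole next to each junction, and $\#E\le Cj^2e^{-\chi j^7}p_0$.

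Consider a path from $b(I)$ to $b(J)$ which avoids the centres of the large faces. It can enter the tiles of $\h$ only at a junction or through the centre of a small face. So it ends with a subpath as in Lemma \ref{l:tile}, starting from a tile of $E$. Therefore
\begin{equation}\label{e:XY}
X_\m(I,J)\le N+CY_0,\qquad\text{where}\quad Y_s=\sum_AX_\h(A+s,J+s)
\end{equation}
and $+s$ denotes the shift by $s$ edges along the boundary of $\h$. Since $\P^{(p')}$ is invariant under re-rooting along the boundary, all the $Y_s$ have the same law.

Let $I''$ and $J''$ be the arcs $I'$ and $J$ extended by $x$ edges in the direction of the shift. Then $(p',I'',J'')\in\mathcal C_{j+1}$. Suppose that $X_\h(I'',J'')\le K_{j+1}$ and apply Lemma \ref{l:add} to these two arcs. Each edge of $Z$ belongs to $E+s$ for at most $\#E$ values of $s$. So the average of $Y_s$ over $0\le s\le x$ is at most
\[
\overline Y=25(N+1)+25K_{j+1}\#E/x ,
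\]
and $Y_s\le j^2\overline Y$ for a proportion at least $1-j^{-2}$ of these $s$. Taking expectations, we get
\[
\P^{(p')}\big(Y_0\le j^2\overline Y\big)\ge(1-j^{-2})\,\P^{(p')}\big(X(I'',J'')\le K_{j+1}\big)\ge(1-j^{-2})\,\frac{m_{j+1}}{g(p')}.
\]
When $Y_0\le j^2\overline Y$ and $j_0$ is large, \eqref{e:XY} gives
\[
X_\m(I,J)\le Cj^4e^{3j^7}+Cj^6e^{4(j+1)^7-\chi j^7}\le K_j .
\]
Summing over the outcomes and using Lemma \ref{l:hide}, we obtain \eqref{e:rec}. \qed

\section{The local geometry of stable maps}\label{s:local}

\subsection{Typical properties}

Consider a property which depends on $\vp,\delta>0$ and becomes weaker as $\delta$ decreases. We say that it holds \emph{typically} if its probability of failure under $\P^{(p)}$ tends to zero when we take the $\limsup$ as $p\to\infty$, then let $\delta\to0$, and then let $\vp\to0$.

\begin{proposition}\label{p:typ}
Divide the distances by $\sqrt p$. The following properties hold typically.
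\begin{enumerate}[(a)]
\item There are at most $p^\alpha/\delta$ edges, and every ball of radius $\vp$ has at least $\delta p^\alpha$ vertices.
\item For every vertex $u$, the vertices at distance $\vp$ from $u$ are connected to each other within $B(u,3\vp)\setminus B(u,\delta)$.
\item On the contour of any face, the arcs with at least $\vp p$ edges have diameter at least $\delta$, and the arcs with at most $\delta p$ edges have diameter at most $\vp$. At most $1/\delta$ faces have degree at least $\vp p$.
\item Every ball of radius $\vp$ contains the contour of a face of diameter at least $\delta$.
\item The paths of $T(\m)$ whose trace has diameter at least $\vp$ have modulus at most $1/\delta$.
\end{enumerate}
The same is true for $\M_n$, with $r_n^2$ in place of $p$.
\end{proposition}

\begin{proof}
The last assertion follows from the others by Lemma \ref{l:reroot}. We note that, by (B1), the distance between two antipodal boundary corners is bounded below in probability.

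\paragraph{Step 1: (a) and (b).}
For $\M_n$, (a) follows from \eqref{e:vol}. In $\cS$, the open ball of radius $2\vp$ around $u$ remains connected when $u$ is removed. Hence the compact set $\{\vp/2\le d(u,\cdot)\le3\vp/2\}$ lies in one component of this ball minus $B(u,2\delta)$, for $\delta$ small enough. By compactness of $\cS$ and approximation of paths, (b) holds typically for $\M_n$. By Lemma \ref{l:reroot}, (a) and (b) hold typically under $\overline\P{}^{(p)}$.

To pass to $\P^{(p)}$, fix $\vartheta>0$ and a boundary corner $o$. Repeatedly peel an edge opposite to $o$, and fill in the holes which do not contain $o$, until the half-perimeter $p'$ is at most $\vartheta p$. Each step keeps about half of the boundary or more, so $p'\ge\vartheta p/3$.

Let $k\in[2p,4p]$. Inserting $2(k-p)$ boundary edges at $o$ turns the possible outcomes into disjoint events under $\P^{(k)}$. The ratio of the probabilities of corresponding outcomes is
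\[
\frac{g(p')/g(p)}{g(p'+k-p)/g(k)}\le C\vartheta^{-a}.
\]
So under $\P^{(p)}$, (a) and (b) typically hold at all the vertices $u$ such that $B(u,3\vp)$ misses the unexplored map. This map contains the vertex of $o$, and by \eqref{e:diam} its diameter is $O(\sqrt\vartheta)$ in probability. We conclude by taking $\vartheta$ small and using two antipodal corners.

\paragraph{Step 2: (c).}
We use (B2). There are boundedly many faces of degree at least $\vp p$, and their rescaled bridges converge to Brownian bridges, which are not constant on any interval. This gives the first and third assertions.

The bridge of a face of degree $2k$ oscillates by $\vp/3$ on some arc of at most $\delta p$ edges with probability at most
\[
C\Big(1+\frac k{\delta p}\Big)\exp\Big(-\frac{c\vp^2p}{k\wedge\delta p}\Big).
\]
The sum of these bounds against $p^\alpha\mu(k)$ tends to $0$ as $\delta\to0$, uniformly in $p$. The same holds for the term of the root face. So with high probability no such oscillation occurs. But if an arc contains two vertices $u,u'$ with $d(u,u')>\vp$, then such an oscillation occurs whenever $y\in B(u,\vp/3)$. Given the map, $y$ is uniform, and by (a) this event has a probability bounded below independently of the $\delta$ in (c). The second assertion follows.

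\paragraph{Step 3: a randomized exploration.}
Fix $\vp$ small. Choose $\vp_1\le\vp/3$ such that (b) holds with high probability for the parameters $(\vp/3,\vp_1)$, and set $\vp'=\vp_1/100$. Choose $\kappa$ such that (a) holds with high probability for $(\vp'/10,\kappa)$. Let $o$ be the root vertex.

Mark each edge independently with probability $p^{-\alpha}$, the mark being revealed when the edge is peeled. Without filling in any hole, keep peeling the edges which have an endpoint at distance less than $\vp'$ from $o$ or from a peeled marked edge. Distances are measured in the explored map; at the end this makes no difference.

Let $A$ be a connected set of vertices containing $o$. Say that the outcome is \emph{adapted} to $A$ if all the edges incident to $A$ are peeled, and all the peeled edges are within distance $2\vp'$ of $A$. If the map satisfies (a), this has conditional probability at least some $c_0(\kappa)>0$, for every $A$. Indeed, cover $A$ by boundedly many balls of radius $\vp'/5$ centred in $A$. It suffices that each of them contains a mark and that there is no mark elsewhere.

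Call a hole \emph{large} if its map has at least $\kappa p^\alpha$ vertices. Since the holes are vertex-disjoint, their half-perimeters satisfy $\E\sum_ip_i^\alpha\le Cp^\alpha$. By uniform integrability of the volume, with high probability the large holes have $p_i/p$ in a compact subset of $(0,\infty)$, and there are boundedly many holes with such perimeters. Given the perimeters, the holes contain Boltzmann maps. So, with probability tending to $1$ as $\delta\to0$, every large hole has the following two properties.
\begin{itemize}
\item It contains an inner face of degree at least $\delta p$.
\item The paths as in Lemma \ref{l:tile} which join the tiles of two of its boundary edges at distance at least $\vp'$ have modulus at most $1/\delta$.
\end{itemize}
For the second property, apply (c) in the hole to see that such edges are macroscopically far apart along its boundary. Then cut this boundary into boundedly many arcs and use Proposition \ref{p:arcs}.

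Since $c_0$ does not depend on $\delta$, Markov's inequality gives the following conclusion. With high probability for the map, \emph{every} connected set $A\ni o$ has an adapted outcome in which all the large holes have these two properties.

\paragraph{Step 4: (d) and (e).}
Using two antipodal roots, it is enough to consider balls and paths at distance at least $5\vp$ from $o$, the paths being shortened below to have diameter at most $2\vp$. For a vertex $u$ at distance at least $4\vp$ from $o$, let $C_u$ be the component of $o$ in the complement of $B(u,\vp_1)$. By (b), it contains all the vertices outside $B(u,\vp/3)$.

Take $A=C_u$. The hole containing $u$ is large and is included in $B(u,\vp/3)$. Together with (c), this proves (d).

We turn to (e). By (c), there are boundedly many faces of diameter at least $\vp'$, and we discard the paths which use their centres. We locate the centre of any other face at one of its vertices. Shorten the remaining paths so that their diameter is in $[\vp,2\vp]$. By (a) and subadditivity, we may restrict to the paths $\gamma$ whose closest point to $o$ is within distance $\vp'$ of a given vertex $u$. Let $\pi$ be a geodesic from $o$ to $u$. For $w\in\gamma$ and $s\in\pi$ we have $d(s,u)=d(o,u)-d(o,s)\le d(w,s)+\vp'$, so that
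\begin{equation}\label{e:stem}
d(w,u)\le2d(w,\pi)+\vp' .
\end{equation}

Take an outcome adapted to $A=\pi\cup C_u\cup B(u,2\vp')$. Call a vertex of $T(\m)$ \emph{blocked} if it lies in the tile of a peeled edge. Blocked vertices are within $4\vp'$ of $A$. By \eqref{e:stem}, those on $\gamma$ are at distance either at most $9\vp'$ or at least $96\vp'$ from $u$. Both cases occur, since $\gamma$ meets $B(u,\vp')$ and $C_u$.

So $\gamma$ has a subpath between blocked vertices of the two kinds, with no blocked vertex in between. Drop its endpoints if they are centres. This subpath stays in the tiles of a single hole, and joins the tiles of two boundary edges at distance at least $80\vp'$. It also visits a point at distance about $50\vp'$ from $u$, which by \eqref{e:stem} is at distance at least $20\vp'$ from $A$. Hence the hole is large. There are boundedly many large holes, so Step 3 bounds the modulus.
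\end{proof}

\subsection{Regular vertices}

\begin{lemma}\label{l:two}
Let $R\ge100R'\ge10^4R''$ and let $u$ be a vertex of a planar map. Assume that the vertices at distance $R$ from $u$ are connected outside $B(u,10R')$, and that those at distance $R'$ are connected in $B(u,3R')\setminus B(u,10R'')$. Then at most one face meets both $B(u,10R'')$ and the complement of $B(u,R)$.
\end{lemma}

\begin{proof}
Suppose that $f$ and $f'$ are two such faces. Form a Jordan curve from a path of the map in $B(u,10R'')$, a chord of $f$, a path of the map outside $B(u,10R')$, and a chord of $f'$. The chord of $f$ cuts its contour into two arcs, one on each side of the curve. Each arc contains a vertex at distance $R'$ from $u$. These two vertices are connected in $B(u,3R')\setminus B(u,10R'')$, which misses the curve. This is a contradiction.
\end{proof}

By \emph{parameters} we mean numbers $K\ge1$ and $\rho_0,\dots,\rho_4>0$ with $\rho_0\le1/100$ and $\rho_{i+1}\le\rho_i/100$. A vertex $z$ is \emph{regular at scale $t$} if the following conditions hold when distances are divided by $t$. We write $B_z=B(z,2\rho_0)$, and we call a face \emph{big} if its diameter is at least $\rho_4$.
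\begin{enumerate}[(R1)]
\item For $u\in B_z$ and $i\in\{1,2,3\}$, the vertices at distance $\rho_i$ from $u$ are connected within $B(u,3\rho_i)\setminus B(u,10\rho_{i+1})$.
\item Some face $f_z$ of diameter at least $10\rho_1$ has its contour in $B(z,\rho_0/4)$.
\item The ball $B_z$ is covered by $K$ balls of radius $\rho_4$ centred in $B_z$. At most $K$ big faces have their contour in $B(z,3\rho_0)$.
\item The paths which avoid the centres of big faces, and whose trace lies in $B_z$ and has diameter at least $\rho_4$, have modulus at most $K$.
\end{enumerate}
Regularity depends only on the embedded ball $B(z,5\rho_0)$ and on the faces whose contour lies in it. By Proposition \ref{p:typ}, for every small enough $\rho_0$ we can choose $\rho_1,\dots,\rho_4,K$ in turn so that, with high probability, all the vertices are regular at scale $\sqrt p$. The next corollary is a local version which is uniform in the perimeter.

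\begin{corollary}\label{c:loc}
For all $\eta,c>0$, there exist $\theta>0$ and parameters with the following property. Let $s$ be large, $t=\theta\sqrt s$ and $p\ge1$. Let $I$ be a boundary arc with at most $s$ edges, and let $U$ be the set of vertices within distance $20t$ of $I$. With $\P_\bullet^{(p)}$-probability at least $1-\eta$:
\begin{enumerate}[(i)]
\item $U$ meets no inner face of degree at least $cs$;
\item every boundary edge with an endpoint in $U$ is within $cs$ steps of $I$ along the boundary;
\item either the map has diameter less than $t/10$, or $U$ is covered by $K$ balls of radius $\rho_0t/8$ and all its vertices are regular at scale $t$.
\end{enumerate}
\end{corollary}

\begin{proof}
We first reduce to the case $p\le Cs$. Extend $I$ on both sides until the bridge of (B1) falls $2\sqrt s$ below its minimum on $I$. The geodesics from the two ends of this window to $y$ stay at distance at least $2\sqrt s$ from $I$. So the $\sqrt s$-neighbourhood of $I$, with its incident inner faces and boundary edges, is determined by the bridge and the slices in the window. If $C$ is large and $p\ge Cs$, the bridge in the window is close in total variation to a simple random walk stopped in the same way. So all the values $p\ge Cs$ give almost the same law to this neighbourhood.

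If $p\le c_1s$ with $c_1$ small, then with high probability no face has degree at least $cs$, so (i) and (ii) hold. Let $c_1s\le p\le Cs$ and apply Proposition \ref{p:typ}. The root face and the faces of degree at least $cs$ have diameter of order $\sqrt s$. So (i) follows for small $\theta$ from (b) and Lemma \ref{l:two}. If (ii) fails, a path of length $20t$, closed up through the root face, separates two boundary arcs of diameter of order $\sqrt s$. For small $\theta$ this contradicts (b).

Now fix $\theta$. If $p\le c_2s$ with $c_2$ small, the diameter is less than $t/10$ with high probability, by \eqref{e:diam}. If $c_2s\le p\le Cs$, then (iii) follows from Proposition \ref{p:typ}.
\end{proof}

\section{Most scales are good around every point}\label{s:scales}

In a map with a distinguished vertex $y$, let $\Omega(x,t)$ be the component of $y$ in the complement of $B(x,t)$. It is empty if $y\in B(x,t)$. The \emph{shell} of $(x,t)$ is
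\[
\{v\in\Omega(x,t/4):\ d(x,v)\le5t\}.
\]
We say that $(x,t)$ is \emph{good} if all the vertices of its shell are regular at scale $t$, and no $K+1$ of them are at mutual distances larger than $\rho_0t/4$. Set $t_k=100^{-k}$.

\subsection{A large deviation estimate}

\begin{proposition}\label{p:ld}
Let $x$ be the root vertex of $\M_n$ and let $y$ be a uniform vertex. For every $A>0$, there exist parameters and a constant $C$ such that, for all $m\ge1$,
\[
\limsup_{n\to\infty}\P\big(\#\{1\le k\le m:\ (x,t_kr_n)\text{ is not good}\}>m/10\big)\le Ce^{-Am}.
\]
\end{proposition}

\begin{proof}
Open the root edge into a face of degree two. The law of $(\M_n,y)$ then has density at most $Cr_n^2$ with respect to $\P^{(1)}_\bullet$, so we work under the latter law. We will choose constants $N$, $\eta$, $c$, $\theta$ and the parameters, in this order. For $0\le i\le m$, set
\[
\tau_i=t_{m+1-i}\,r_n\qquad\text{and}\qquad s_i=(\tau_i/\theta)^2 .
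\]

\paragraph{The stages.}
We explore the map in stages, always filling in the holes which do not contain $y$. The exploration \emph{ends} when the hole is reduced to $y$, which is then an endpoint of the last peeled edge.

In stage $0$, we peel an edge at a vertex of the hole which is closest to $x$. We stop when the perimeter exceeds $s_0$, or the hole is at distance $10\tau_0$ from $x$, or the exploration ends. Let $\mathcal A$ be the event that it has not ended. Outside $\mathcal A$ all the shells are empty. By the martingale property of the perimeter and \eqref{e:diam},
\[
\P^{(1)}_\bullet(\mathcal A)\le C(\theta)/s_0 .
\]

At the start of stage $i\ge1$, let $\h$ be the map in the hole and let $Z$ be the set of junctions. We peel an edge at a vertex of the current hole which is closest to $Z$ in $\h$. Such a vertex can be found from the explored map. The stage is \emph{complete} when the hole is at distance $10\tau_i$ from $Z$, or when the exploration ends. It is \emph{interrupted} as soon as the faces revealed during this stage have more than $s_i$ edges on the hole. In both cases we go on to the next stage.

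A closest vertex is always a junction, except at the very first step. Hence the edges of a face which remain on the hole form an arc with no junction inside. New junctions are endpoints of peeled edges. So at the start of stage $i$, the set $Z$ is within distance $\sum_{j<i}(10\tau_j+1)\le\tau_i/9$ of $x$.

Call stage $i$ \emph{successful} if it is complete, the vertices of $\h$ at distance between $\tau_i/8$ and $5\tau_i$ from $Z$ are regular in $\h$ at scale $\tau_i$, and no $K+1$ of them are at mutual distances larger than $\rho_0\tau_i/4$. This is determined by the explored map at the end of the stage. The stages after the end of the exploration count as successful.

The shell of $(x,\tau_i)$ is included in the above set of vertices. Around these vertices, regularity in $\h$ and in the whole map are the same thing, because the balls involved miss $Z$. So if stage $i$ is successful, then $(x,\tau_i)$ is good.

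\paragraph{Few huge faces are present at most stages.}
Let $\xi_j$ be the degree of the face revealed at the last step of stage $j$, and $0$ if there is none. Say that $j$ is \emph{active} at stage $i>j$ if $\xi_j>2^{j-i}s_i/400$. Let $\zeta_j$ be the number of stages at which $j$ is active.

For $j\ge1$, a face of degree larger than $s_j+1$ stops stage $j$. Since $h^\downarrow$ is decreasing, such a face has degree larger than $\lambda s_j$ with conditional probability at most $C\lambda^{-\beta}$, whatever the perimeter. Since $s_i/s_j=10^{4(i-j)}$, we get
\[
\E\big[e^{\zeta_j}\mid\text{previous stages}\big]\le C_0,
\]
where $C_0$ depends only on $\mathbf q$. By the martingale property of the perimeter, we also have $\E[e^{\zeta_0};\mathcal A]\le C(\theta)/s_0$.

Call a stage \emph{calm} if at most $N$ indices are active. The number of stages which are not calm is at most $\sum_j\zeta_j/N$. Hence
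\begin{equation}\label{e:calm}
\P_\bullet^{(1)}\big(\mathcal A,\ \text{more than }m/20\text{ stages are not calm}\big)\le\frac{C(\theta)}{s_0}\,C_0^m\,e^{-Nm/20}.
\end{equation}

\paragraph{Calm stages are likely to be successful.}
Consider a calm stage $i$ and write $s=s_i$. Outside the arcs of the active faces, the hole has at most
\[
\sum_{j<i}\big(s_j+2^{j-i}s/400\big)\le s/200
\]
edges. So $Z$ is covered by at most $N$ arcs of total length at most $s/100$. Take $c\le1/(200N)$, and apply Corollary \ref{c:loc} to each arc with error probability $\eta/(2N)$. Replace $K$ by $NK$. When the conclusions of the corollary hold, the stage is successful unless it is interrupted.

Call a boundary edge of $\h$ \emph{far} if it is more than $cs$ steps away from these arcs. The far edges form at most $N$ intervals. By (ii), none of them is peeled or glued during the stage. So each interval either remains on the hole or is cut off in a single step. Let $Q$ be the number of edges of the hole which are not far. Initially $Q\le s/50$, and an interruption requires $Q>s$. Now $Q$ has the same increments as the perimeter, except at the at most $N$ steps which cut off far edges, where it decreases.

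So, by (i), an interruption forces the perimeter to increase by $s/(2N+2)$ after one of $N+1$ stopping times, before any face of degree at least $cs$ is revealed. Since $h^\downarrow$ is decreasing, the probability of each such increase is at most its probability for the walk $(S_n)$. This tends to zero as $c\to0$. Indeed, for small $\epsilon$, the walk is unlikely to move that much in $\epsilon s^\beta$ steps, by \eqref{e:max}, whereas for $c$ smaller still it is likely to make a jump larger than $cs$ in that time. We choose $c$ so that the total probability is at most $\eta/2$.

Thus, given the past, a calm stage is successful with probability at least $1-\eta$. Therefore
\begin{equation}\label{e:succ}
\P_\bullet^{(1)}\big(\mathcal A,\ \text{more than }m/20\text{ stages are calm and not successful}\big)\le\frac{C(\theta)}{s_0}\,2^m\eta^{m/20}.
\end{equation}
Finally $r_n^2/s_0=\theta^210^{4(m+1)}$. The proposition follows from \eqref{e:calm} and \eqref{e:succ} by taking $N$ large and $\eta$ small.
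\end{proof}

\subsection{Consequences for subsequential limits}\label{ss:setting}

Fix $A$ with $e^A=10^{10}$, and fix the parameters given by Proposition \ref{p:ld}. Since $\Ch$ is compact, the left-hand side in Theorem \ref{t:main} is tight. We add to it the following data:
\begin{itemize}
\item a sequence $(x_j^n)_{j\ge1}$ of independent uniform vertices;
\item the number of edges divided by $n$;
\item the indicators that $(x^n_j,t_kr_n)$ is good, for each choice of $y$ among $y_1^n,y_2^n,y_3^n$;
\item the indicators of the events in Proposition \ref{p:typ}, for rational $\vp,\delta$.
\end{itemize}
From any subsequence we can extract another one along which all of this converges in law. By Skorokhod's theorem we may assume that it converges almost surely. We write $G\subset\cS\times\Ch$ for the limit of $G_n$, and $x_j$ for the limit of $x^n_j$. From now on, distances in $\M_n$ are divided by $r_n$.

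Say that $x\in\cS$ is \emph{$k$-good} if, for some $j$, we have $d(x,x_j)\le t_k/100$ and $(x_j^n,t_k)$ is good for all large $n$. Almost surely, the following two properties hold.
\begin{enumerate}[(G1)]
\item For each choice of $y$ among the marked points and for \emph{every} $x\in\cS$, the set of $k$ such that $x$ is $k$-good has lower density at least $9/10$.
\item There are (other) parameters, with $\rho_0$ arbitrarily small, for which all the vertices of $\M_n$ are regular at scale $1$ for all large $n$.
\end{enumerate}

Property (G2) follows from Proposition \ref{p:typ}. For (G1), note that by \eqref{e:vol} the points $x_j$ with $j\le10^{9m}$ form a $t_m/100$-net of $\cS$ for all large $m$. On the event that there are at most $C'n$ edges, the law of a uniform vertex has density at most $2C'$ with respect to that of the root vertex. So Proposition \ref{p:ld} and the Borel--Cantelli lemma show that, for all large $m$, each of these $10^{9m}$ points has at most $m/10$ bad scales among the first $m$.

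\section{Subsequential limits are round carpets}\label{s:limits}

Diameters in $\Ch$ refer to the spherical metric.

\subsection{Distortion bounds}

\begin{lemma}\label{l:circle}
For every $K$ there exists $L$ with the following property. Consider finitely many round disks of $\Ch$ with disjoint interiors, carrying a weight of energy at most $3K$. Then for a set of $r\in(1,L)$ of positive measure, the disks which meet the circle $\{|z|=r\}$ have total weight less than $1$, once at most two of them are omitted.
\end{lemma}

\begin{proof}
Say that $r$ is \emph{central} for a disk $D$ if $D$ meets both $\{|z|=r/10\}$ and $\{|z|=10r\}$. In that case $D$ contains a disk of radius $4.95r$ within distance $r/10$ of the origin, so it covers more than a third of $\{|z|=r\}$. Hence $r$ is central for at most two disks, which we omit.

Let $\lambda_D$ be the measure, for $dr/r$, of the set of $r\in(1,L)$ which are not central for $D$ and such that $D$ meets $\{|z|=r\}$. Then $\lambda_D\le2\log10$. Moreover, $D\cap\{1/2\le|z|\le2L\}$ has area at least $c\lambda_D^2$ for the metric $|dz|/|z|$. So $\sum_D\lambda_D^2\le C\log(4L)$. By Cauchy--Schwarz, the average over $\log r\in(0,\log L)$ of the remaining weight is at most $C\sqrt{K\log(4L)}/\log L$, which is less than $1$ for large $L$.
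\end{proof}

Let $z$ be regular at scale $t$, and divide the distances by $t$. Let $N(z)$ be the union of the disks of the ordinary vertices located in $B(z,\rho_0)$. It is connected.

\begin{lemma}\label{l:sep}
Let $\Delta,\Delta'$ be disjoint closed round disks such that the annulus between them is a M\"obius image of $\{1<|z|<L\}$. If $N(z)$ meets both of them, then there is a vertex $u$ such that one of $\Delta,\Delta'$ meets no disk $D_w$ with $w$ ordinary and $d(w,u)\ge2\rho_1$.
\end{lemma}

\begin{proof}
By (R1) and Lemma \ref{l:two}, for each $u\in B_z$:
\begin{equation}\label{e:one}
\text{at most one face meets both }B(u,10\rho_4)\text{ and the complement of }B(u,\rho_2).
\end{equation}
With (R3), this shows that at most $2K$ big faces meet $B_z$. Give weight $1$ to their centres, and use the weight of (R4) elsewhere. The energy is at most $3K$. A path of weight less than $1$ which has an ordinary vertex in $B(z,3\rho_0/2)$ then uses no centre of a big face, and its trace has diameter less than $\rho_4$.

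Lemma \ref{l:circle} provides a circle $\mathcal C$ which separates $\Delta$ from $\Delta'$, and which we take in general position. The interstices of the packing are triangles, so the disks met by $\mathcal C$ form a closed walk in the triangulation. This walk consists of at most two omitted vertices and at most two paths of weight less than $1$. Since $\mathcal C$ meets $N(z)$, the walk has an ordinary vertex located at some $u\in B(z,\rho_0)$.

Follow the walk from this vertex in both directions. It stays in $B(u,9\rho_4)$ until it reaches an omitted centre of a big face. Unless both omitted vertices are centres of big faces, this accounts for all its ordinary vertices. If both are, then the two faces meet $B(u,10\rho_4)$, and by \eqref{e:one} one of them lies in $B(u,\rho_2)$. The remaining path starts next to this face. In all cases, the ordinary vertices of the walk lie in $B(u,2\rho_2)$.

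By (R1) with $i=1$, the ordinary vertices at distance at least $2\rho_1$ from $u$ are connected by paths of ordinary vertices which avoid $B(u,9\rho_2)$. The disks along these paths miss $\mathcal C$, so they all lie on the same side of it.
\end{proof}

\begin{lemma}\label{l:koebe}
There is $M\ge1$, depending only on $K$, such that the following holds. If $z$ is regular and the three marked vertices are at mutual distances larger than $4\rho_1$, then
\[
\diam N(z)\le M\diam D_{f_z}.
\]
\end{lemma}

\begin{proof}
We may assume that $\Delta=D_{f_z}$ is small. Let $\Delta'$ be the complement of the concentric open disk for which the annulus has ratio $L$. This open disk has diameter at most $2L\diam\Delta$, so $\Delta'$ contains two of the points $0,1,\infty$. Hence $\Delta'$ meets the disks of two marked vertices. On the other hand, $\Delta$ meets $N(z)$, and it touches the disks of ordinary vertices located all along the contour of $f_z$.

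Thus, for every $u$, both $\Delta$ and $\Delta'$ meet the disk of an ordinary vertex at distance at least $2\rho_1$ from $u$. By Lemma \ref{l:sep}, $N(z)$ misses $\Delta'$.
\end{proof}

\subsection{The limit is a homeomorphism}

\begin{proposition}\label{p:homeo}
In the setting of Subsection \ref{ss:setting}, almost surely, $G$ is the graph of a homeomorphism $\varphi$ from $\cS$ onto a round carpet $\cR$. The closures of the components of $\Ch\setminus\cR$ are exactly the non-degenerate limits of disks of faces.
\end{proposition}

\begin{proof}
We fix a realization which satisfies (G1) and (G2). The projection of $G$ on $\cS$ is onto.

\paragraph{Step 1: distinct points have distinct images.}
Suppose that $(x,\zeta)$ and $(x',\zeta)$ belong to $G$, with $x\ne x'$. Apply (G2) with $\rho_0$ smaller than $d(x,x')$ and than the distances between the marked points. The union of all the ordinary disks is connected and contains $0,1,\infty$. It is covered by a bounded number of sets $N(z)$.

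Take disks of ordinary vertices converging to $x$ and $x'$ which come within $o(1)$ of $\zeta$. For large $n$, one of the sets $N(z)$ must cross an annulus of ratio $L$ centred at $\zeta$, whose inner disk $\Delta$ meets these two disks and whose outer disk $\Delta'$ contains two of the points $0,1,\infty$. This contradicts Lemma \ref{l:sep}.

\paragraph{Step 2: each point has a single image.}
We return to the fixed parameters of Subsection \ref{ss:setting}. Let $x\in\cS$. After relabelling, we may assume that $x\notin\{y_1,y_2\}$, and we take $y=y_1$. Fix a small $\vp>0$.

There are boundedly many faces with $\diam D_f\ge\vp$. Along a further subsequence, their contours converge to compact subsets of $\cS$. By (G2) and \eqref{e:one}, at most one of these sets contains $x$ without being reduced to $\{x\}$. Call the corresponding face $F$, if it exists.

By (G1), we can choose $k$ large such that $x$ is $k$-good. Let $(x^n,t)$ be the corresponding good pair, with $t=t_k$. As $k$ is large, the above faces other than $F$ stay away from $\{t/8\le d(x,\cdot)\le6t\}$, and $F$ has diameter larger than $t$. Moreover $y_2^n\in\Omega(x^n,t)$, because $x$ is not a cut point. For $z$ in the shell, $f_z$ is then none of the above faces, and Lemma \ref{l:koebe} gives $\diam N(z)\le M\vp$.

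Consider a path of the triangulation from $B(x^n,t/2)$ to $\Omega(x^n,t)$. When it enters $\Omega(x^n,t)$, it uses an ordinary vertex of the shell, or the centre of a face which meets the shell. The shell is covered by $K$ balls of radius $\rho_0t/4$ centred in it. So the disks of all these vertices, except $D_F$, lie in $K$ round disks of radius $(M+1)\vp$. Merging those which intersect, we cover them by disjoint closed round disks $\Delta_1,\Delta_2,\dots$ of total radius at most $K(M+1)\vp$.

The complement $O$ of $D_F\cup\bigcup_i\Delta_i$ is connected, since it is obtained from a round disk, or from the sphere, by removing disjoint round disks. Let $N$ be the union of the ordinary disks located in $B(x^n,t/2)$. Let $N'$ be the union of the disks along a path of the map from $y_1^n$ to $y_2^n$ in $\Omega(x^n,t)$. Both sets are connected and miss the interior of $D_F$. The set $N'$ has diameter of order $1$, so it meets $O$.

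If $N$ also met $O$, a curve joining them in $O$ would yield a path of the triangulation which avoids all the disks found above. This is impossible. So $N$ lies in one of the $\Delta_i$, and the fibre of $G$ over $x$ has diameter at most $2K(M+1)\vp$. Since $\vp$ is arbitrary, this fibre is a single point.

\paragraph{Step 3: the image.}
By Steps 1 and 2, the compact set $G$ is the graph of a continuous injection $\varphi$. In particular, the diameters of the ordinary disks tend to zero uniformly.

An interstice is bounded by three mutually tangent disks, at least two of which are ordinary. One of the two regions left by these three disks is therefore small. The other disks cannot all lie in that region, by our normalization, so it is the interstice. Hence the interstices are uniformly small too.

It follows that any point outside $\varphi(\cS)$ has a neighbourhood which lies in the disk of a face for large $n$. Conversely, a non-degenerate limit of disks of faces has its interior outside $\varphi(\cS)$ and its boundary in $\varphi(\cS)$. This proves the last assertion. Since $\cS$ is homeomorphic to the Sierpi\'nski carpet, $\cR=\varphi(\cS)$ is a round carpet.
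\end{proof}

\section{Uniqueness of the limit}\label{s:unique}

The boundaries of the components of $\Ch\setminus\cR$ are called the \emph{peripheral circles}. They are pairwise disjoint, and they are exactly the Jordan curves which do not separate $\cR$ \cite{Why}. Their squared diameters are summable.

\subsection{A covering estimate}

Take $y=y_1$ and define $\Omega(x,t)$ in $\cS$ as in a map. Set $\Hull(x,t)=\cS\setminus\Omega(x,t)$, which is compact and connected. Fix a compact set $Q\subset\cS\setminus\{y\}$. Since $\cS$ has no cut points, the diameter of $\Hull(x,t)$ tends to $0$ as $t\to0$, uniformly in $x\in Q$.

For $H\subset\cS$, let $\lambda(H)$ be the supremum of the diameters of the arcs of peripheral circles contained in $\varphi(H)$. Whole circles count as arcs.

\begin{lemma}\label{l:hull}
There is a constant $M'$ such that, for all large $k$ and all $k$-good $x\in Q$,
\[
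\diam\varphi\big(\Hull(x,3t_k)\big)\le M'\,\lambda\big(\Hull(x,t_k)\big).
\]
\end{lemma}

\begin{proof}
Write $t=t_k$, $H=\Hull(x,t)$ and $\lambda=\lambda(H)$. Let
\[
\Sigma=\{v\in\Omega(x,t/2):\ d(x,v)\le3t\}.
\]
The points of $\Sigma$ are limits of vertices of the shell of a good pair. So $\Sigma$ is covered by $K$ balls of radius $\rho_0t/2$ centred in $\Sigma$. Passing to the limit in Lemma \ref{l:koebe}, we find for each $z\in\Sigma$ a peripheral circle $C_z\subset\varphi(B(z,\rho_0t/4))$ such that
\[
\diam\varphi\big(B(z,3\rho_0t/4)\big)\le M\diam C_z .
\]
In particular, $\diam C_{z'}\le M\diam C_z$ whenever $z,z'\in\Sigma$ and $d(z,z')\le\rho_0t/2$. If $d(x,z)\le3t/4$, then $\diam C_z\le\lambda$. Any other point of $\Sigma$ is joined to such a point by a piece of geodesic towards $x$, which stays in $\Sigma$. Chaining along it, we see that $\varphi(\Sigma)$ is covered by $K$ round disks of radius $M_1\lambda$, where $M_1=M^{2+6/\rho_0}$.

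Next, any curve of $\Ch$ from $\varphi(H)$ to $\varphi(y)$ comes within distance $\lambda$ of $\varphi(\Sigma)$. To see this, note that the boundary of $H$ in $\cS$ lies in $\Sigma$, and consider the last point $\zeta$ of the curve in $\varphi(H)$. If $\zeta\notin\varphi(\Sigma)$, the curve next enters a complementary disk, and leaves it at a point outside $\varphi(H)$. Then $\zeta$ lies on an arc of a peripheral circle which is contained in $\varphi(H)$ and ends in $\varphi(\Sigma)$. This arc has diameter at most $\lambda$.

Enlarge the radii of the $K$ disks by $\lambda$, and merge them into disjoint closed round disks of total radius at most $K(M_1+1)\lambda$. Their complement is connected and, for large $k$, contains $\varphi(y)$. So these disks cover $\varphi(H)\cup\varphi(\Sigma)$. The connected set $\varphi(B(x,3t))$ is therefore included in one of them, say $\Delta$.

Finally, $\cR\setminus\Delta$ is connected. Indeed, join two of its points by a circular arc outside $\Delta$, and replace each crossing of a complementary disk by an arc of its boundary which avoids $\Delta$. Hence $\cR\setminus\Delta\subset\varphi(\Omega(x,3t))$, that is, $\varphi(\Hull(x,3t))\subset\Delta$.
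\end{proof}

Now consider two subsequential limits $\varphi$ and $\varphi'$, possibly obtained from two weight sequences with the same $\alpha$. The array of distances between the points $y_i$ and $x_j$ has the same law in both cases, and the marked space $\cS$ is recovered from it by completion. So we may define $\varphi$ and $\varphi'$ on the same $\cS$, conditionally independent given this array.

\begin{proposition}\label{p:null}
Almost surely, for every locally Lipschitz map $F$ from an open subset of $\Ch\times\Ch$ to $\mathbb C$, the image under $F$ of $\{(\varphi(x),\varphi'(x)):x\in\cS\}$ has zero area. In particular, $\cR$ has zero area.
\end{proposition}

\begin{proof}
Let $Q_k$ be the set of points of $Q$ which are $k$-good for both limits. Choose a maximal family of disjoint balls $B(z_j,t_k)$ centred in $Q_k$. The corresponding hulls are disjoint or nested. Indeed, if each of two balls lies in the set $\Omega$ of the other, then the hulls are disjoint; otherwise one hull contains the other.

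Keep only the maximal hulls $H_j=\Hull(z_j,t_k)$. Every point of $Q_k$ is within distance $2t_k$ of one of them, and the $2t_k$-neighbourhood of $H_j$ is included in $\widehat H_j=\Hull(z_j,3t_k)$. So the $\widehat H_j$ cover $Q_k$.

Let $\epsilon_k=\max_j\diam\varphi(H_j)$, which tends to zero. Since the $H_j$ are disjoint, Lemma \ref{l:hull} gives
\[
\sum_j\big(\diam\varphi(\widehat H_j)\big)^2\le M'^2\sum_j\lambda(H_j)^2\le M'^2\sum_{C\text{ peripheral}}\mathrm{length}(C)\,\big(\epsilon_k\wedge\diam C\big).
\]
The right-hand side tends to zero by dominated convergence. The same holds for $\varphi'$, with the same sets $\widehat H_j$.

Restrict $F$ to a compact set on which it is Lipschitz, and let $A_k$ be the image of $\bigcup_j\widehat H_j$ under $F\circ(\varphi,\varphi')$. The area of $A_k$ tends to zero. By (G1), each point of the image of $Q$ belongs to $A_k$ for a set of $k$ of lower density at least $4/5$. By Fatou's lemma applied to $m^{-1}\sum_{k\le m}\mathbf 1_{A_k}$, the image of $Q$ has zero area. We conclude by taking countable unions.
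\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{p:rigid}
Almost surely, $\varphi'=\varphi$ or $\varphi'=\overline\varphi$.
\end{proposition}

\begin{proof}
The homeomorphism $\psi=\varphi'\circ\varphi^{-1}$ maps peripheral circles to peripheral circles. Extending it radially in each complementary disk, we get a homeomorphism of $\Ch$. Replacing $\varphi'$ by its conjugate if needed, we assume that it preserves the orientation. Say that two open disks are \emph{strictly nested} if one contains the closure of the other.

\paragraph{Step 1.}
We claim that there is no M\"obius map $m$ such that three distinct complementary disks $D$ of $\cR$ are strictly nested with their images $m\psi(D)$.

Suppose otherwise, and use a coordinate in which $\infty\notin\cR$. By Proposition \ref{p:null}, the finite values of $z-m\psi(z)$, for $z\in\cR$, form a set of zero area. So for some arbitrarily small $c\in\mathbb C$, the map $\Psi=m\psi+c$ has no fixed point in $\cR$. The three strict nestings persist. The fixed points of $\Psi$ form a compact set, so they lie in finitely many complementary disks. By the Lefschetz formula, the fixed point indices of $\Psi$ in the complementary disks add up to $2$.

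We now use the circle index lemma (Lemma 2.2 of \cite{HS93}). It states that an orientation-preserving homeomorphism without fixed points between two circles of the plane has non-negative index, and that the index is $1$ if one of the two disks contains the other. It applies to $D$, in a suitable coordinate, unless $\overline D\cup\Psi(\overline D)=\Ch$. In that case $\Psi$ has no fixed point outside $D$, so the index in $D$ is $2$. Thus all the indices are non-negative, and three of them are equal to $1$. This is a contradiction.

\paragraph{Step 2.}
We claim that $\psi$ preserves the conformal modulus of the annulus between any two complementary disks $D_1,D_2$.

Normalize both carpets so that $D_1$ and $\psi(D_1)$ are centred at $0$, and $D_2$ and $\psi(D_2)$ are centred at $\infty$. Take a third disk $D_3$. Multiplying $\psi$ by a complex constant, we can make $D_3$ and $\psi(D_3)$ concentric. Each of the three pairs $(D_i,\psi(D_i))$ is now either strictly nested or made of equal disks.

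If the two moduli differ, then at least one pair is strictly nested. So at most two pairs are made of equal disks. Take a coordinate in which these disks are centred at $0$ or $\infty$, and compose $\psi$ with a dilation close to the identity. All three pairs are then strictly nested, which contradicts Step 1.

\paragraph{Step 3.}
The annulus between two disks of radii $r,r'\to0$ which converge to points $z\ne z'$ is conformally equivalent to one of ratio $(1+o(1))|z-z'|^2/(rr')$. Every point of $\cR$ is a limit of complementary disks. Applying Step 2 to disks converging to four points, the radii cancel, and we find that $\psi$ preserves the absolute values of cross-ratios on $\cR$.

Since $\psi$ fixes $0,1,\infty$, it follows that $\psi$ is a Euclidean isometry on $\cR\setminus\{\infty\}$ which fixes $0$ and $1$. So on $\cR$ it is the identity or the complex conjugation.
\end{proof}

\subsection{Proofs of the main results}

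\begin{proof}[Proof of Theorem \ref{t:main}]
By Propositions \ref{p:homeo} and \ref{p:null}, every subsequential limit is a homeomorphism onto a round carpet of zero area. Apply Proposition \ref{p:rigid} to two conditionally independent copies of the same limit. This shows that the pair $\{\varphi,\overline\varphi\}$ is determined by the marked space; the auxiliary points $x_j$ play no role, since they are sampled independently of $\varphi$ given this space. Applied to two different limits, the proposition shows that this pair depends neither on the subsequence nor on $\mathbf q$.

The law of $\M_n$ is invariant under reflection, and a reflection conjugates the normalized packing. So each element of the pair has conditional probability $1/2$. All the subsequential limits therefore have the same law.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:faces}]
By Proposition \ref{p:typ} (c), the contours of the faces $f^n_i$, parametrized by length divided by $r_n^2$, are tight. Add them to the data of Subsection \ref{ss:setting}, together with the rescaled degrees. The limits $\ell_i$ of these degrees are positive and distinct.

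By the same property (c), a sequence of faces has non-vanishing diameter if and only if it has non-vanishing rescaled degree. Moreover, $\partial D_f$ is within Hausdorff distance $o(1)$ of the disks of the vertices of $f$, and $\varphi$ is a homeomorphism. So by Proposition \ref{p:homeo}, the disks $D_{f_i^n}$ converge, and their limits $D_i$ enumerate the closed complementary disks of $\cR$.

It remains to see that $\ell_i$ is determined by $\cS$, $y_1$ and the curve $\varphi^{-1}(\partial D_i)$. The disks tangent to $D_{f_i^n}$ appear in the order of the contour. So the limiting contour is a monotone parametrization of this curve. The density of the law of $(\M_n,y_1^n)$ with respect to the pointed Boltzmann law depends only on the number of vertices. So by (B2), the distance to $y_1$ along the limiting contour is a Brownian bridge of duration $\ell_i$, up to a cyclic shift and an additive constant. This duration can be recovered from the unparametrized path, by counting its crossings of a fine grid of levels. Hence the joint law of the limit is unique.
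\end{proof}

\section{Discussion}\label{s:disc}

\subsection{Relation with conformal loop ensembles}

In view of \cite{MSW,Kam}, we expect $\cR$ to be a round uniformization of the $\mathrm{CLE}_\kappa$ carpet with $\kappa=4/(a-1)$, and the $\ell_i$ to be the quantum lengths of the loops. We have not proved this. Round uniformizations of CLE carpets are studied in \cite{Nta,DM,ABRW}. Proposition \ref{p:rigid} uses only the conclusion of Proposition \ref{p:null}. So it would be enough to couple the stable carpet with such a uniformization in a way that satisfies Lemma \ref{l:hull} at most scales.

For $\alpha=3/2$, a conformally invariant metric on the loops of $\mathrm{CLE}_4$ is constructed in \cite{KKMT}. It is expected to describe the dual distances between the large faces. It would be interesting to know whether these distances can be read on the disks $D_i$ alone.

\subsection{Other models and embeddings}

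We conditioned the maps to have at least $n$ vertices in order to compare their law with the Boltzmann measure, in Lemma \ref{l:reroot} and Proposition \ref{p:ld}. We have not treated maps with exactly $n$ vertices or with a fixed perimeter.

The restriction $\alpha\ge3/2$ is necessary, since for smaller $\alpha$ the faces touch in the limit \cite{CMR}. In Lemma \ref{l:hide}, it is what allows an arc to be removed in a time $o(p^\beta)$. For $3/2$-stable maps, the gain is only logarithmic.

Finally, we used the fact that in a circle packing a whole face can be blocked at unit cost. For the uniformization of the surface obtained by gluing regular polygons, the cost of a face is instead an $H^{1/2}$ norm along its contour. Proposition \ref{p:arcs} does not control this norm, and we leave the convergence of that embedding open.

\end{document}
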